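\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\title{$p$-adic Schwarz lemmas for finitely generated groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\ZZ}{\mathbb{Z}}
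\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove the Schwarz lemma with Waldschmidt's Dirichlet exponent, up to an arbitrary $\eps$, for finitely generated subgroups of $K^d$, where $K$ is any finite extension of $\Qp$. The only hypothesis is a weak Diophantine condition, which holds for all groups of algebraic points and cannot be omitted. Without it, we obtain the exact exponent for well distributed subsets of the closure of the group. The lemmas of Serre, Robba and Roy require a product structure. We replace it by the torsion points of a $p$-divisible group, whose position is controlled with the Fargues--Fontaine curve.
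\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

An analytic function with many zeros is small. This principle, known in transcendence theory as the Schwarz lemma, was first used for $p$-adic functions of several variables by Serre \cite{Serre} in his study of exponentials. In one variable it is enough to count the zeros. In several variables their position matters, since a linear form already vanishes on a whole hyperplane.

The zeros of an auxiliary function usually form a box
\[
\Gamma_N=\{a_1\gamma_1+\dots+a_\ell\gamma_\ell : a_i\in\ZZ,\ -N\le a_i\le N\}
\]
in a finitely generated subgroup $\Gamma$ of a $d$-dimensional vector space. Waldschmidt \cite[\S1.3 and Chapter 7]{Wald} attached to $\Gamma$ the Dirichlet exponent
\[
\mu(\Gamma)=\min_U\frac{\rk_\ZZ(\Gamma/\Gamma\cap U)}{d-\dim U},
\]
where $U$ runs over the proper subspaces. Linear algebra gives a non-zero polynomial of degree $O(N^{\mu(\Gamma)})$ vanishing on $\Gamma_N$. The Schwarz lemma problem asks for the converse: does an analytic function vanishing on $\Gamma_N$ behave like a function of one variable with $N^{\mu(\Gamma)-\eps}$ zeros, at least if $\Gamma$ consists of algebraic points or is generic? For polynomials the corresponding bound on the degree is Masser's zero estimate \cite{Masser}. It allowed Waldschmidt \cite{Wald81} to prove his theorem on exponentials in several variables without the missing lemma.

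The known Schwarz lemmas concern point sets which are close to a Cartesian product. Serre treated dense subgroups of $\Zp^d$, and Bombieri and Lang \cite{BL} well distributed subsets of $\mathbb{C}^d$. Robba \cite{Robba} treated well distributed sets over $p$-adic fields, and his conjecture on general perturbations of products was proved by Roy \cite{Roy}. Here the $p$-adic problem has a difficulty of its own. The real span of a subgroup of $\mathbb{C}^d$ is always a product $\RR^a\times\mathbb{C}^b$ in suitable coordinates, but a compact subgroup of $K^d$ is in general far from being a product. Take for instance the integers of a cubic field in which $p$ is inert, mapped to $K^2$ by two of the three embeddings. The Dirichlet exponent is $3/2$, while the product subgroups of the closure only account for the exponent $1$. We know of no earlier result which reaches $3/2$ in this example.

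In this paper we solve the problem over every finite extension $K$ of $\Qp$. Call $\Gamma\subset K^d$ \emph{Diophantine} if the non-zero determinants of $d$ elements of $\Gamma_N$ have absolute value at least $\exp(-N^{o(1)})$. We write $|f|_R$ for the supremum of $|f|$ on the polydisc $B(R)\subset\Cp^d$ of radius $R$.

\begin{maintheorem}[see Theorem \ref{thm:main}]
Let $\Gamma\subset\cO_K^d$ be a finitely generated Diophantine subgroup spanning $K^d$, and let $r>1$ and $\eps>0$. For all large $N$, all $t\ge1$ and all $R\ge r$, every analytic function $f$ on $B(R)$ which vanishes to order $t$ on $\Gamma_N$ satisfies
\[
|f|_r\le (r/R)^{tN^{\mu(\Gamma)-\eps}}\,|f|_R .
\]
\end{maintheorem}

This applies to all groups of algebraic points and to almost all groups. The exponent $\mu(\Gamma)$ cannot be increased, and the statement fails for certain Liouville groups (Example \ref{ex:liouville}). We do not know whether the $\eps$ can always be removed, or whether $K$ can be replaced by $\Cp$.

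There is also a statement without $\eps$ and without Diophantine hypothesis. For a compact subgroup $T\subset K^d$, define $\mu_p(T)$ like $\mu(\Gamma)$, using ranks over $\Zp$.

\begin{maintheorem}[see Theorem \ref{thm:nets}]
Let $T\subset\cO_K^d$ be a closed subgroup spanning $K^d$ and let $r>1$. There is $c>0$ such that, for $R\ge r$ and $0<\rho\le1$, every analytic function $f$ on $B(R)$ with a zero of order $t$ within distance $\rho$ of each point of $T$ satisfies
\[
|f|_r\le (r/R)^{ct\rho^{-\mu_p(T)}}\,|f|_R .
\]
The exponent $\mu_p(T)$ is optimal.
\end{maintheorem}

In the cubic example this gives exactly $3/2$.

The first part of the paper provides the substitute for a product structure. The classification of Scholze and Weinstein \cite{SW} attaches to $T$ a formal group of dimension $d$, whose points are characters of $T$. This is the basis of the $p$-adic Fourier theory of Kings and Sprang \cite{KS} and of Graham, van Hoften and Howe \cite{GHH}, which extends that of Schneider and Teitelbaum \cite{ST}. A torsion point of large valuation is a character of finite order which is close to a polynomial of small degree. Because $T$ is defined over $K$, there are enough such points to give:

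\begin{maintheorem}[see Theorem \ref{thm:chain}]
Let $\pi\colon\ZZ^\ell\to K^d$ be a homomorphism whose image spans $K^d$, and let $\eta>0$. There are subgroups $\ZZ^\ell=\Lambda_0\supsetneq\Lambda_1\supsetneq\cdots$, with successive indices bounded independently of $\pi$, such that the characteristic function of $\Lambda_k$ is congruent modulo $p$ to a polynomial in $\pi(x)$ of degree at most $[\ZZ^\ell:\Lambda_k]^{(1+\eta)/d}$.
\end{maintheorem}

In the second part we use these polynomials to separate the points of $\Gamma_N$. We have no control over the shape of the $\Lambda_k$, so we follow the chain only until some subgroup becomes critical, and then pass to this subgroup and to the quotient. This kind of induction is familiar from the Brascamp--Lieb inequalities \cite{BCCT}. Subquotients play a similar role in algebraic interpolation estimates, see \cite{FN}.

\part{$p$-adic lattices and their formal groups}
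We attach a formal group to a finitely generated $\Zp$-submodule of $\Cp^d$ and translate its slopes into two statements on polynomials, Proposition \ref{prop:tube} and Theorem \ref{thm:chain}.

\section{The formal group of a lattice}

\begin{notation}
Let $\cO$ be the valuation ring of $\Cp$, with maximal ideal $\frm$. We normalize $v(p)=1$ and $|p|=p^{-1}$, and $\Cp^d$ carries the maximum norm, so that $v(X)=\min_i v(X_i)$. The letter $K$ denotes a finite extension of $\Qp$ in $\Cp$. A \emph{$p$-adic lattice} is a finitely generated $\Zp$-submodule $T\subset\Cp^d$ which spans $\Cp^d$, where $d\ge1$. Its rank is denoted by $h$.
\end{notation}

The slope of an isoclinic $p$-divisible group is its dimension divided by its height. By the slopes of a $p$-divisible group over $\cO$ we mean those of its special fibre. Let $\cX$ be the Fargues--Fontaine curve of $\Cp$, with its point $\infty$. We use the following results.

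\begin{theorem}[{Scholze--Weinstein \cite[Theorem B, Theorem 5.1.4, Proposition 5.1.6]{SW}}]\label{thm:SW}\
\begin{enumerate}
\item The functor sending $G$ to $T_pG$, together with the Hodge--Tate subspace $W=\Lie G\otimes\Cp$ of $T_pG\otimes\Cp(-1)$, is an equivalence from $p$-divisible groups over $\cO$ to finite free $\Zp$-modules equipped with such a subspace.
\item The reduction of $G$ to $\cO/p$ is isogenous to the base change of a $p$-divisible group over $\overline{\mathbb{F}}_p$.
\item Let $\cF=T_pG\otimes\cO_\cX$, and let $\cF\subset\cE\subset\cF(\infty)$ be the vector bundle with $\cE/\cF=W$ inside $\cF(\infty)/\cF=T_pG\otimes\Cp(-1)$. The Harder--Narasimhan slopes of $\cE$ are the slopes of $G$, with the same multiplicities.
\end{enumerate}
\end{theorem}

Let $T$ be a $p$-adic lattice and let $W\subset\Hom(T,\Cp)$ be the space of linear forms on $\Cp^d$. As in \cite{KS} and \cite{GHH}, let $G$ be the $p$-divisible group with $T_pG=\Hom(T,\Zp(1))$ and Hodge--Tate subspace $W$. It has height $h$ and dimension $d$. By Cartier duality $T=\Hom(G,\mu_{p^\infty})$, and the inclusion $T\subset\Cp^d=W^\vee$ sends a homomorphism to its differential.

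A non-zero homomorphism $\Qp/\Zp\to\mu_{p^\infty}$ has differential zero. Hence $G$ has no \'etale quotient, and it is a formal group $\operatorname{Spf}\cO[[X_1,\dots,X_d]]$. We call it the \emph{formal group of $T$}.

Each $x\in T$ is given by a series $e_x\in\cO[[X]]$ with constant term $1$, and $(x,\zeta)\mapsto e_x(\zeta)$ is a perfect pairing between $T/p^nT$ and $G[p^n](\cO)$. Let $L\in\Cp[[X]]^d$ be the logarithm of $G$, written in the basis of $W$ given by the coordinates of $\Cp^d$. Comparing differentials gives $e_x=\exp\langle x,L\rangle$. Therefore
\begin{equation}\label{eq:Palpha}
e_x(X)=\sum_\alpha P_\alpha(x)X^\alpha,\qquad \deg P_\alpha\le|\alpha|,\quad P_\alpha(T)\subset\cO,
\end{equation}
with polynomials $P_\alpha$ on $\Cp^d$. For $T=\Zp$ these are the binomial coefficients, and for $T=\cO_K$ they are the polynomials of \cite[\S4]{ST}.

\section{Slopes and multiplication by $p$}
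A homomorphism of formal groups does not decrease the valuation of a point, and the points of valuation at least a given number form a subgroup.

\begin{lemma}\label{lem:slopes}
Let $G$ be a $p$-divisible group over $\cO$ with slopes in $[\lambda_-,\lambda_+]$, where $\lambda_->0$. There is $c>0$ such that for all $n\ge0$ and $X\in G(\cO)$:
\begin{enumerate}
\item $v([p^n]X)\ge\min(1,cp^{n/\lambda_+}v(X))$;
\item if $[p^n]X=0$, then $v(X)\ge cp^{-n/\lambda_-}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work with points modulo $p$ and with $\bar v=\min(v,1)$. By Theorem \ref{thm:SW}(2) and the Dieudonn\'e--Manin classification, there are homomorphisms $a\colon G\to H$ and $b\colon H\to G$ over $\cO/p$ with $ba=[p^k]$, where $H=\prod H_j$ and $H_j$ is a formal group over $\mathbb{F}_p$ on which $[p^{d_j}]$ raises the coordinates to the power $p^{h_j}$. The $d_j/h_j$ are the slopes of $G$. On $H_j$ one has $\bar v([p^{md_j}]Y)=\min(1,p^{mh_j}\bar v(Y))$, so that on $H$
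\[
\min(1,c_1p^{n/\lambda_+}\bar v(Y))\le\bar v([p^n]Y)\le c_2p^{n/\lambda_-}\bar v(Y)
\]
with constants $c_1,c_2>0$. Now (1) follows from $[p^{n+k}]=b[p^n]a$.

If $[p^n]X=0$, the second inequality gives $\bar v([p^k]X)\ge\bar v(aX)\ge c_2^{-1}p^{-n/\lambda_-}$. The coordinates are nilpotent on $G[p^k]$ over $\cO/p$, say $X_i^m=0$ for all $i$. Hence $m\,v(X)\ge\bar v([p^k]X)$, which proves (2).
\end{proof}

\section{Lattices over local fields}
The next statement is where we use that $T$ is defined over $K$. Its proof is the Galois argument by which Fargues and Fontaine \cite[Chapitre 10]{FF} show that weakly admissible filtered isocrystals are admissible. For the comparison of Newton and Harder--Narasimhan polygons over $\Cp$, see \cite{Fargues}.

\begin{proposition}\label{prop:flag}
Let $T\subset K^d$ be a $p$-adic lattice with formal group $G$. Let $\lambda_1>\dots>\lambda_s>0$ be the slopes of $G$, with multiplicities $h_1,\dots,h_s$.
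\begin{enumerate}
\item There are homomorphisms $G_i\to G$ which identify $T_pG_1\subset\dots\subset T_pG_s=T_pG$ with a chain of direct summands, such that $G_i$ has slopes $\lambda_1,\dots,\lambda_i$ with multiplicities $h_1,\dots,h_i$.
\item There is a proper subspace $U\subset\Cp^d$ with $\rk_{\Zp}(T/T\cap U)\le\lambda_1^{-1}(d-\dim U)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $\Gal(\overline K/K)$ acts on $\cX$ and fixes $\infty$. Let it act trivially on $T$, hence by the cyclotomic character on $V=T_pG\otimes\Qp$. The induced action on $\cF(\infty)/\cF=\Hom(T,\Cp)$ is the action on values. It preserves $W$, because $T\subset K^d$. So it preserves $\cE$, and also the Harder--Narasimhan filtration $\cE_1\subset\dots\subset\cE_s=\cE$.

The function field of $\cX$ is $F=\Frac(B_{\mathrm{cris}}^{\varphi=1})$. Its Galois invariants are $\Qp$, since the invariants of $\Frac B_{\mathrm{cris}}$ form the maximal unramified subfield of $K$. The generic fibre of $\cE_i$ is a Galois stable subspace of $V\otimes F$. As the action on $V$ is by scalars, the reduced row echelon basis of this subspace, with respect to a basis of $V$, has invariant coefficients. Thus the subspace is $V_i\otimes F$ for some $V_i\subset V$.

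Since $\cE_i$ is saturated in $\cE$, it is the modification of $V_i\otimes\cO_\cX$ along $W_i=W\cap(V_i\otimes\Cp(-1))$. By Theorem \ref{thm:SW}(1) and (3), the groups $G_i$ attached to the pairs $(T_pG\cap V_i,W_i)$ satisfy (1).

Let $U$ be the span of the annihilator of $V_1$ in $T$. Then $T/T\cap U$ has rank at most $h_1$. The space $W_1$ consists of the linear forms vanishing on $U$, so $d-\dim U=\dim G_1=\lambda_1h_1$. This gives (2).
\end{proof}

\section{Polynomials near a lattice}
We start with a crude estimate.

\begin{lemma}\label{lem:mahler}
Let $x_1,\dots,x_d$ be a basis of $\Cp^d$ and $P$ a polynomial of degree at most $n$ with $|P|\le1$ on $\sum\ZZ x_i$. Then $|P(\sum u_ix_i)|\le(p\max(1,|u|))^n$ for all $u\in\Cp^d$.
\end{lemma}
\begin{proof}
By Newton's formula, $P(\sum u_ix_i)$ is an $\cO$-linear combination of the products $\prod_i\binom{u_i}{\alpha_i}$ with $|\alpha|\le n$, and $v(m!)\le m$.
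\end{proof}

For a $p$-adic lattice $T$ and $\rho\ge0$, write $\|P\|_\rho$ for the supremum of $|P|$ on $T+B(\rho)$. The following finer estimate is needed only for Theorem \ref{thm:nets}. Its proof uses the pairing of \cite[\S4]{ST}, in several variables.

\begin{proposition}\label{prop:tube}
Let $\lambda$ be the largest slope of the formal group of $T$. There are $C,\rho_0>0$ such that for every polynomial $P$ of degree at most $D$ and all $0<\rho\le\rho_0$
\[
\|P\|_\rho\le p^{CD\rho^{1/\lambda}}\|P\|_0 .
\]
\end{proposition}
\begin{proof}
For $F\in\Cp[[X]]$, let $\{P,F\}$ be the value at $w=0$ of $P(\partial/\partial w)F(L^{-1}(w))$. It depends only on the terms of $F$ of degree at most $D$, and
\[
\{P,L^\beta\exp\langle z,L\rangle\}=(\partial^\beta P)(z)\qquad(z\in\Cp^d).
\]
Put $\|P\|_G=\max_\alpha|\{P,X^\alpha\}|$.

Let $\delta_n=c^{-1}p^{-n/\lambda}$, with $c$ from Lemma \ref{lem:slopes}. If $v(X)\ge\delta_n$, then $v([p^n]X)\ge1$, so $|L(X)|=p^n|L([p^n]X)|\le c_1p^n$ for a constant $c_1$. For $x\in T$ and $|y|\le\rho_n:=p^{-n-2}/c_1$, the series $e_x\exp\langle y,L\rangle$ is therefore bounded by $1$ on this polydisc. Its coefficients in degree at most $D$ are bounded by $p^{\delta_nD}$, and pairing with $P$ gives
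\begin{equation}\label{eq:upper}
\|P\|_{\rho_n}\le p^{\delta_nD}\|P\|_G .
\end{equation}

Now let $F\in\cO[[X]]$ and $m\ge0$, and let $x$ run over representatives of $T/p^mT$. Let $F_x\in\cO[[X]]$ be the trace of $Fe_{-x}$ along the finite free map $[p^m]$, so that $F_x([p^m]X)=\sum_{\zeta\in G[p^m](\cO)}(Fe_{-x})(X+_G\zeta)$. By orthogonality of characters,
\[
p^{mh}F=\sum_xe_x\cdot(F_x\circ[p^m]).
\]
As $L^{-1}$ converges near $0$, there is a constant $c_0$, depending only on $G$ and $L$, such that $F_x\circ[p^m]=\sum_\beta b_{x,\beta}(p^mL)^\beta$ with $|b_{x,\beta}|\le c_0^{|\beta|}$. Pairing with $P$ and using Cauchy's inequalities, we get
\begin{equation}\label{eq:lower}
\|P\|_G\le p^{mh}\|P\|_{c_0p^{-m}} .
\end{equation}

Apply \eqref{eq:upper} and \eqref{eq:lower} to $P^j$, take $j$-th roots and let $j\to\infty$. This removes the factor $p^{mh}$. Letting $m\to\infty$ then gives $\|P\|_{\rho_n}\le p^{\delta_nD}\|P\|_0$. It remains to choose $n$ with $\rho_{n+1}<\rho\le\rho_n$.
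\end{proof}

\section{Torsion points and characteristic functions}
We write $\one_S$ for the characteristic function of a set $S$. Congruences modulo $p$ are congruences between $\cO$-valued functions.

\begin{proposition}\label{prop:idempotent}
Let $T\subset K^d$ be a $p$-adic lattice. There are a constant $C$ and open subgroups $T'\subset T$ of arbitrarily large index $M$, such that $\one_{T'}$ is congruent modulo $p$ on $T$ to a polynomial of degree at most $CM^{1/d}(1+\log_pM)$.
\end{proposition}
\begin{proof}
We use Proposition \ref{prop:flag}. For $n\ge1$ put $n_i=\lfloor n\lambda_i\rfloor$, and let $A\subset G(\cO)$ be the sum of the images of the groups $G_i[p^{n_i}](\cO)$. Then $A\cong\prod_i(\ZZ/p^{n_i})^{h_i}$. Since $\sum\lambda_ih_i=d$, its order $M$ is at least $p^{nd-h}$. Lemma \ref{lem:slopes}(2), applied to each $G_i$, shows that $v(\zeta)\ge cp^{-n}$ for all $\zeta\in A$.

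The annihilator $T'$ of $A$ has index $M$, and by \eqref{eq:Palpha}
\[
\one_{T'}(x)=\frac1M\sum_{\zeta\in A}e_x(\zeta)=\sum_\alpha P_\alpha(x)\cdot\frac1M\sum_{\zeta\in A}\zeta^\alpha\qquad(x\in T).
\]
The terms with $|\alpha|\ge c^{-1}p^n(1+\log_pM)$ are divisible by $p$, and $p^n\le p^{h}M^{1/d}$.
\end{proof}

In the second part the lattice will vary with $N$, so we need a uniform version. Call a homomorphism to $K^d$ \emph{spanning} if its image spans $K^d$.

\begin{theorem}\label{thm:chain}
Let $\ell\ge1$ and $\eta>0$. There is $q=q(K,\ell,\eta)$ with the following property. Let $\Lambda$ be a free abelian group of rank $\ell$ and $\pi\colon\Lambda\to K^d$ a spanning homomorphism, $d\ge1$. Then there are subgroups $\Lambda=\Lambda_0\supset\Lambda_1\supset\cdots$ with $1<[\Lambda_k:\Lambda_{k+1}]\le q$, and polynomials $E_k$ on $\Cp^d$, such that
\[
\deg E_k\le[\Lambda:\Lambda_k]^{(1+\eta)/d},\qquad E_k\circ\pi\equiv\one_{\Lambda_k}\pmod p\quad\text{on }\Lambda .
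\]
\end{theorem}
\begin{proof}
As $d\le\ell$, we may fix $d$. A \emph{step} for $\pi$ consists of a subgroup $\Lambda'\subset\Lambda$ of $p$-power index $M>1$ and a polynomial $f$ with
\[
f\circ\pi\equiv\one_{\Lambda'}\pmod p,\qquad (\log_pM+3)\deg f\le M^{(1+\eta)/d}.
\]
Proposition \ref{prop:idempotent}, applied to the closure of $\pi(\Lambda)$, shows that every spanning $\pi$ has a step.

We claim that $M$ can be bounded independently of $\pi$. Steps are unaffected by a change of coordinates in $\mathrm{GL}_d(K)$. So we may assume that the matrix of $\pi$ has entries in $\cO_K$ and has a $d\times d$ minor which is a unit. These matrices form a compact set. Since a polynomial is uniformly continuous on $\cO^d$, a step for $\pi$ is also a step for all nearby matrices. This proves the claim and defines $q$.

Choose successively a step $(\Lambda_{j+1},f_j)$ for $\pi|_{\Lambda_j}$, of index $M_j\le q$. Fix $k$. By descending induction on $j\le k$ we construct a polynomial $g_j$ of degree at most $\delta_j=\lfloor[\Lambda_j:\Lambda_k]^{(1+\eta)/d}\rfloor$ with $g_j\circ\pi\equiv\one_{\Lambda_k}$ on $\Lambda_j$. Take $g_k=1$, and suppose that $g_{j+1}$ is given.

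Choose $x_1,\dots,x_d\in\pi(\Lambda_j)$ with determinant of maximal absolute value. Then $\pi(\Lambda_j)\subset\sum\cO_Kx_i$ and $M_jx_i\in\pi(\Lambda_{j+1})$. Lemma \ref{lem:mahler} gives $|g_{j+1}|\le(pM_j)^{\delta_{j+1}}$ on $\pi(\Lambda_j)$. Put
\[
g_j=f_j^{\,m}g_{j+1},\qquad m=\delta_{j+1}(\log_pM_j+1)+1 .
\]
Then $g_j\circ\pi$ is congruent to $g_{j+1}\circ\pi$ on $\Lambda_{j+1}$ and to $0$ on the rest of $\Lambda_j$. As $\delta_{j+1}$ and $\deg f_j$ are at least $1$, we have $\deg g_j\le\delta_{j+1}(\log_pM_j+3)\deg f_j\le\delta_j$. Finally put $E_k=g_0$.
\end{proof}

\part{Schwarz lemmas}
We first state the results and deduce the lemma for well distributed sets from Proposition \ref{prop:tube}. We then use Theorem \ref{thm:chain} to find a large subset of $\Gamma_N$ with Lagrange polynomials of small norm. Such a set cannot lie on an analytic hypersurface of small degree.

\section{Degrees and Dirichlet exponents}
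A series $f=\sum a_\alpha z^\alpha$ over $\Cp$ is analytic on $B(R)$ if $|a_\alpha|R^{|\alpha|}\to0$. Then $|f|_r=\max|a_\alpha|r^{|\alpha|}$ for $r\le R$. Vanishing to order $t$ always means vanishing to order at least $t$.

\begin{definition}
For $f\ne0$, the \emph{degree} $\deg_rf$ is the largest $|\alpha|$ with $|a_\alpha|r^{|\alpha|}=|f|_r$.
\end{definition}

The degree is non-decreasing in $r$, and
\begin{equation}\label{eq:degree}
|f|_r\le(r/R)^{\deg_rf}|f|_R\qquad(r\le R).
\end{equation}
So our task is to bound $\deg_rf$ from below. For $r>1$ the degree is invariant under translation by $\cO^d$. In particular $\deg_rf\ge t$ if $f$ vanishes to order $t$ at a point of $\cO^d$.

\begin{notation}
We fix $\gamma_1,\dots,\gamma_\ell\in\cO_K^d$ spanning $K^d$. Let $\Gamma$ be the group they generate and $\Gamma_N$ the box from the introduction. For a $p$-adic lattice $T$ put
\[
\mu(\Gamma)=\min_{U\subsetneq\Cp^d}\frac{\rk_\ZZ(\Gamma/\Gamma\cap U)}{d-\dim U},\qquad
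\mu_p(T)=\min_{U\subsetneq\Cp^d}\frac{\rk_{\Zp}(T/T\cap U)}{d-\dim U}.
\]
\end{notation}

\begin{definition}
The group $\Gamma$ is \emph{Diophantine} if, for every $\eta>0$ and all sufficiently large $N$, each determinant $\det(x_1,\dots,x_d)$ with $x_i\in\Gamma_N$ is zero or has absolute value at least $p^{-N^\eta}$.
\end{definition}

\section{The main result}

\begin{theorem}\label{thm:main}
Assume that $\Gamma$ is Diophantine, and let $r>1$ and $\eps>0$. There is $N_0$ such that for all $N\ge N_0$, $t\ge1$ and $R\ge r$, every analytic function $f$ on $B(R)$ which vanishes to order $t$ on $\Gamma_N$ satisfies
\[
|f|_r\le(r/R)^{tN^{\mu(\Gamma)-\eps}}|f|_R .
\]
\end{theorem}

\begin{corollary}
The conclusion of Theorem \ref{thm:main} holds whenever the coordinates of the $\gamma_i$ are algebraic numbers. For $\ell\ge d$ it holds, with $\mu(\Gamma)=\ell/d$, for almost all $(\gamma_i)\in(\cO_K^d)^\ell$.
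\end{corollary}
\begin{proof}
The determinants in question are the values at $(\gamma_i)$ of $N^{O(1)}$ polynomials of degree $d$ with integer coefficients of size $O(N^d)$. In the algebraic case, Liouville's inequality bounds the non-zero values from below by $N^{-O(1)}$.

In general, each of these polynomials which is not identically zero has Gauss norm $\gg N^{-d}$. The set where its absolute value is less than $\delta$ therefore has measure $\ll(N^d\delta)^\theta$, for some $\theta>0$. By the Borel--Cantelli lemma almost all $\Gamma$ are Diophantine. Moreover, almost all $\Gamma$ have rank $\ell$ and satisfy $\rk(\Gamma\cap U)\le\dim U$ for every proper subspace $U$, which gives $\mu(\Gamma)=\ell/d$.
\end{proof}

\begin{remark}\label{rem:optimal}
Let $U$ realize the minimum $\mu=\mu(\Gamma)$ and put $d'=d-\dim U$. The image of $\Gamma_N$ in $\Cp^d/U$ has $O(N^{\mu d'})$ elements, so a non-zero polynomial of degree $O(N^\mu)$ vanishes on it. Letting $R\to\infty$ shows that no exponent larger than $\mu$ is possible.
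\end{remark}

\begin{example}\label{ex:liouville}
The Diophantine hypothesis cannot be omitted. Let $K$ be the unramified quadratic extension, with $\cO_K=\Zp[\beta]$. Let $\xi=\sum_jp^{k_j}$, with partial sums $s_j$, and put $N_j=2^{s_j}$. We choose $k_{j+1}\ge N_j^4$. Let $\Gamma$ be generated by $(1,0)$, $(0,1)$ and $(\xi,\beta)$. Since $1,\xi,\beta$ are linearly independent over $\QQ$, no line contains a subgroup of rank two, and $\mu(\Gamma)=3/2$.

For $N=N_j$ let $\phi$ be the Lagrange polynomial with $\phi(b+c\beta)=c(\xi-s_j)$ for all integers $b,c\in[-N,N]$. The nodes have mutual distances at least $1/(2N)$, so
\[
|\phi|_{p^2}\le p^{-N^4}(2p^2N)^{(2N+1)^2}\le1
\]
for large $j$. Let $f$ be the product of the factors $z_1-\phi(z_2)-m$, for the integers $m$ between $-(1+s_j)N$ and $(1+s_j)N$. Then $f$ vanishes on $\Gamma_N$, but $|f|_p=p^{-n}|f|_{p^2}$ with $n=O(N\log N)$.
\end{example}

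\section{Well distributed sets}

\begin{theorem}\label{thm:nets}
Let $T\subset\cO_K^d$ be a $p$-adic lattice and $r>1$. There is $c>0$ with the following property. Let $R\ge r$, $t\ge1$ and $0<\rho\le1$, and let $f$ be analytic on $B(R)$, with a zero of order $t$ within distance $\rho$ of each point of $T$. Then
\[
|f|_r\le(r/R)^{ct\rho^{-\mu_p(T)}}|f|_R .
\]
The statement is false for every exponent larger than $\mu_p(T)$.
\end{theorem}
\begin{proof}
Let $f\ne0$ and $\nu=\deg_rf\ge t$, and let $f_D$ be the part of $f$ of degree at most $D$. For $s\le1$ and $D\ge\nu$ we have
\[
|f-f_D|_s\le(s/r)^{D+1}|f|_r,\qquad |f_D|_s\ge(s/r)^\nu|f|_r .
\]
By Lemma \ref{lem:mahler} there is $C_1\ge1$ with $|P|_{p^{-k}}\le C_1^{\deg P}\sup_{p^kT}|P|$ for all polynomials $P$ and all $k\ge0$. Fix $s=p^{-k}$ with $s/r\le C_1^{-2}$. Then $\sup_{p^kT}|f_{2\nu}|\ge(s/r)^{2\nu}|f|_r>|f-f_{2\nu}|_s$, and hence
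\[
\|f\|_0\ge(s/r)^{2\nu}|f|_r .
\]
Fix an integer $A$ with $r^{-A}\le(s/r)^2$. Then $|f-f_{A\nu}|_1<\|f\|_0$, so $f$ and $f_{A\nu}$ have the same norms $\|\cdot\|_{\rho'}$ for $0\le\rho'\le1$.

Suppose that $p\rho\le\min(1,\rho_0)$, with $\rho_0$ from Proposition \ref{prop:tube}. Expanding $f$ around its zeros and applying that proposition to $f_{A\nu}$ gives
\[
\|f\|_0\le p^{-t}\|f\|_{p\rho}\le p^{-t+CA\nu(p\rho)^{1/\lambda}}\|f\|_0 .
\]
Thus $\nu\ge ct\rho^{-1/\lambda}$. For the remaining $\rho$ this follows from $\nu\ge t$, after decreasing $c$. By Proposition \ref{prop:flag}(2) we have $1/\lambda\ge\mu_p(T)$, and \eqref{eq:degree} gives the estimate.

For the last assertion, let $U$ realize $\mu_p(T)$. Apply the argument of Remark \ref{rem:optimal} to a set of representatives of $T/T\cap U$ modulo $p^n$.
\end{proof}

If $T$ is the closure of $\Gamma$ and $p^n\le N$, every point of $T$ is within $p^{-n}$ of $\Gamma_N$. So the inequality of Theorem \ref{thm:main} holds for every $\Gamma$ with $ctN^{\mu_p(T)}$ in the exponent. One always has $\mu_p(T)\le\mu(\Gamma)$, and $\mu_p(T)=1$ in Example \ref{ex:liouville}.

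\section{Interpolation sets}

\begin{definition}
Let $\sigma\ge1$. A finite set $S\subset\cO^d$ has \emph{cost at most $\sigma$} if for each $x\in S$ there is a polynomial $Q_x$ which equals $1$ at $x$, vanishes on the rest of $S$, and is bounded by $p^\sigma$ on $B(p)$.
\end{definition}

This notion is invariant under $\mathrm{GL}_d(\cO)$ and under translation by $\cO^d$. The next two lemmas say that costs add in a fibration and multiply when passing to cosets.

\begin{lemma}\label{lem:fibre}
Let $S'\subset\cO^{d'}$ and $S''\subset\cO^{d''}$ have costs at most $\sigma'$ and $\sigma''$. Let $\widetilde S\subset\cO^{d'}\times\cO^{d''}$ project bijectively onto $S''$. Then $(S'\times0)+\widetilde S$ has $\#S'\cdot\#S''$ elements and cost at most $\sigma'+\sigma''$.
\end{lemma}
\begin{proof}
For $x\in S'$ and $(y',y'')\in\widetilde S$, use the polynomial $Q_x(z'-y')Q_{y''}(z'')$.
\end{proof}

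\begin{lemma}\label{lem:cosets}
Let $\pi\colon\Lambda\to\cO^d$ be a homomorphism and $A$ a set of representatives for a subgroup $\Lambda'\subset\Lambda$ of finite index. Let $E$ be a polynomial with $E\circ\pi\equiv\one_{\Lambda'}\pmod p$, bounded by $p^\tau$ on $B(p)$, where $\tau\ge1$. If $Y\subset\pi(\Lambda')$ has cost at most $\sigma$, then $\pi(A)+Y$ has $\#A\cdot\#Y$ elements and cost at most $4\sigma\tau$.
\end{lemma}
\begin{proof}
Put $m=\lceil\sigma\rceil+1\le3\sigma$, and consider the polynomials
\[
E(z-\pi(a))^m\,Q_y(z-\pi(a))\qquad(a\in A,\ y\in Y).
\]
They are bounded by $p^{4\sigma\tau}$ on $B(p)$. The matrix of their values at the points $\pi(a')+y'$ is congruent to the identity modulo $p$. So these points are distinct, and the matrix can be inverted over $\cO$.
\end{proof}

The link with analytic functions is a count of monomials after Weierstrass division, as in the approach of Binyamini and Novikov \cite{BN} to the method of Bombieri and Pila.

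\begin{proposition}\label{prop:zeros}
Let $1<r\le p$ with $r\in p^\QQ$. There is $c=c(p,r,d)>0$ such that every analytic function $f\ne0$ on $B(r)$ which vanishes to order $t$ on a set $S$ of cost at most $\sigma$ satisfies
\[
\deg_rf\ge c\,t\,\#S/\sigma^{d-1}.
\]
\end{proposition}
\begin{proof}
Put $\nu=\deg_rf$. After scaling $B(r)$ to the unit polydisc and $f$ to norm one, the reduction of $f$ has total degree $\nu$. A change of coordinates in $\mathrm{GL}_d(\cO)$ therefore makes $f$ distinguished of degree $\nu$ in $z_d$. By Weierstrass division \cite[5.2.1]{BGR}, every analytic $g$ on $B(r)$ is then congruent modulo $f$ to a function $g^*$ of degree less than $\nu$ in $z_d$, with $|g^*|_r\le|g|_r$.

Let $J(g)$ be the vector of Taylor coefficients of $g$ of order less than $t$ at the points of $S$. Then $|J(g)|\le|g|_1$ and $J(g^*)=J(g)$. For $x\in S$ put
\[
H_x=\sum_{j=t}^{2t-1}\binom{2t-1}{j}Q_x^{\,j}(1-Q_x)^{2t-1-j}.
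\]
This is divisible by $Q_x^t$, and $1-H_x$ is divisible by $(1-Q_x)^t$. So $J$ maps the functions $g=H_x\cdot(z-x)^\alpha$, for $x\in S$ and $|\alpha|<t$, to the standard basis. They satisfy $|g|_r\le p^{3t\sigma}$.

Let $n$ be the least integer with $r^n>p^{3t\sigma}$. Deleting from each $g^*$ the terms of degree at least $n$ changes $J(g^*)$ by a vector with entries in $\frm$. The truncated functions are thus linearly independent. They lie in a space of dimension at most $\nu n^{d-1}$, so
\[
\#S\cdot t^d/d!\le\#S\binom{t+d-1}{d}\le\nu n^{d-1}.
\]
As $n=O(t\sigma)$, the result follows.
\end{proof}

\section{Euclidean lattices and critical subgroups}
A \emph{Euclidean lattice} is a free abelian group $\Lambda$ of finite rank with a Euclidean norm on $\Lambda\otimes\RR$. We write $\Lambda(\kappa)$ for the set of its vectors of length at most $\kappa$. A subgroup $\Delta$ is \emph{primitive} if $\Lambda/\Delta$ is torsion free. The quotient is then a Euclidean lattice, and $\covol\Lambda=\covol\Delta\cdot\covol(\Lambda/\Delta)$.

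\begin{definition}
Let $\pi\colon\Lambda\to\cO_K^d$ be spanning, where now $d\ge0$. Write $d(\Delta)$ for the dimension of the span of $\pi(\Delta)$, and let $D,\kappa,\cL\ge1$.
\begin{enumerate}
\item The pair $(\Lambda,\pi)$ is \emph{$D$-dense} if $\covol(\Lambda/\Delta)\le D^{d(\Delta)-d}$ for all primitive $\Delta\subsetneq\Lambda$.
\item It is \emph{$(\kappa,\cL)$-separated} if, for all $x_1,\dots,x_j\in\Lambda(\kappa)$, the vector $\pi(x_1)\wedge\dots\wedge\pi(x_j)$ is zero or has maximum norm at least $p^{-\cL}$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:transference}
Let $(\Lambda,\pi)$ be $D$-dense of rank at most $\ell$, and put $b=\ell\cdot\ell!$. Then $\Lambda(b)$ spans $\Lambda\otimes\RR$, and every point of $\Lambda\otimes\RR$ is within distance $b$ of $\Lambda$.
\end{lemma}
\begin{proof}
All torsion free quotients of rank one have covolume at most $1$. So the non-zero vectors of the dual lattice have length at least $1$. By Mahler's transference theorem \cite[VIII.5]{Cassels}, the successive minima of $\Lambda$ are at most $\ell!$. Both assertions follow.
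\end{proof}

\begin{proposition}\label{prop:induction}
Let $\ell\ge0$ and $\eta>0$. There is $\kappa=\kappa(K,\ell,\eta)\ge1$ with the following property. If $(\Lambda,\pi)$ has rank at most $\ell$ and is $D$-dense and $(\kappa,\cL)$-separated, then $\pi(\Lambda(\kappa))$ contains a set with at least $D^d/\kappa$ elements and cost at most $\kappa\cL^\ell D^{1+\eta}$.
\end{proposition}
\begin{proof}
If $d=0$ the set $\{0\}$ will do, and this covers $\ell=0$. Let $\ell\ge1$, let $\kappa'$ be the constant for $\ell-1$, and take $q$ from Theorem \ref{thm:chain} and $b$ from Lemma \ref{lem:transference}. We show that $\kappa=24qb\kappa'^2$ works. We may assume that $\Lambda$ has rank $\ell$ and that $d\ge1$.

Let $\Lambda_k$ and $E_k$ be as in Theorem \ref{thm:chain}, and put $D_k=D\,[\Lambda:\Lambda_k]^{-1/d}$. Fix the largest $k$ such that $D_k\ge1$ and $(\Lambda_k,\pi)$ is $D_k$-dense. It exists, since $k=0$ qualifies and $D_k\to0$.

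\smallskip
\emph{Claim.} There is a set $Y\subset\pi(\Lambda_k(3qb\kappa'))$ with at least $D_k^d/(q\kappa'^2)$ elements and cost at most $2\kappa'\cL^{\ell-1}D_k^{1+\eta}$.
\smallskip

If $D_{k+1}<1$, then $D_k^d<q$ and we take $Y=\{0\}$. Otherwise some primitive $\Delta_0\subsetneq\Lambda_{k+1}$ satisfies
\[
\covol(\Lambda_{k+1}/\Delta_0)>D_{k+1}^{d'-d},\qquad d'=d(\Delta_0).
\]
We have $\Delta_0\ne0$, because $\covol(\Lambda_{k+1})D_{k+1}^d=\covol(\Lambda)D^d\le1$. Put $\Delta=\Lambda_k\cap\RR\Delta_0$. Both $\Delta$ and $\Lambda_k/\Delta$ have rank less than $\ell$. Since $\Lambda_{k+1}/\Delta_0$ has index at most $q$ in $\Lambda_k/\Delta$, and $D_{k+1}\le D_k$, the subgroup $\Delta$ is critical in the sense that
\begin{equation}\label{eq:critical}
\covol(\Lambda_k/\Delta)\ge q^{-1}D_k^{d'-d}.
\end{equation}
After a change of coordinates in $\mathrm{GL}_d(\cO_K)$, the span of $\pi(\Delta)$ is $K^{d'}\times0$. We obtain spanning homomorphisms
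\[
\pi'\colon\Delta\to\cO_K^{d'},\qquad\pi''\colon\Lambda_k/\Delta\to\cO_K^{d-d'} .
\]

Consider first the subgroup. For primitive $\Delta'\subsetneq\Delta$, the density of $\Lambda_k$ and \eqref{eq:critical} give
\[
\covol(\Delta/\Delta')=\frac{\covol(\Lambda_k/\Delta')}{\covol(\Lambda_k/\Delta)}\le qD_k^{d(\Delta')-d'} .
\]
So $(\Delta,\pi')$ becomes $D_k$-dense when its norm is divided by $q$. It is then $(\kappa',\cL)$-separated, as $q\kappa'\le\kappa$. By induction there is a set $S'\subset\pi'(\Delta(q\kappa'))$ with at least $D_k^{d'}/\kappa'$ elements and cost at most $\kappa'\cL^{\ell-1}D_k^{1+\eta}$. Here and below, lengths refer to the original norm. By Lemma \ref{lem:transference}, the set $\Delta(qb)$ spans $\Delta\otimes\RR$, and $\Delta$ has covering radius at most $qb$.

The quotient $(\Lambda_k/\Delta,\pi'')$ is $D_k$-dense, because its quotients are quotients of $\Lambda_k$ with the same codimensions of spans. Its vectors of length at most $\kappa'$ lift to $\Lambda_k(\kappa'+qb)$. Given such lifts $x_1,\dots,x_j$, choose $y_1,\dots,y_{d'}\in\Delta(qb)$ with linearly independent images under $\pi'$. Then
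\[
\Bigl|\bigwedge_i\pi(y_i)\wedge\bigwedge_i\pi(x_i)\Bigr|=\bigl|\det(\pi'(y_i))\bigr|\cdot\Bigl|\bigwedge_i\pi''(x_i)\Bigr|,
\]
and the determinant is non-zero and integral. Hence the quotient is $(\kappa',\cL)$-separated. By induction we obtain a set $S''$ with at least $D_k^{d-d'}/\kappa'$ elements and the same bound on the cost. Lift it to $\pi(\Lambda_k(\kappa'+qb))$ and apply Lemma \ref{lem:fibre}. This proves the claim.

\smallskip
By Lemma \ref{lem:transference} there are $d$ vectors in $\Lambda(b)$ with linearly independent images. Their determinant has absolute value at least $p^{-\cL}$, so in this basis the points of $B(p)$ have coordinates bounded by $p^{\cL+1}$. As $|E_k|\le1$ on $\pi(\Lambda)$, Lemma \ref{lem:mahler} shows that $E_k$ is bounded on $B(p)$ by $p^\tau$, with
\[
\tau=3\cL\,[\Lambda:\Lambda_k]^{(1+\eta)/d}=3\cL\,(D/D_k)^{1+\eta}.
\]
Lemma \ref{lem:transference}, applied to $\Lambda_k$, gives a set $A\subset\Lambda(b)$ of representatives for $\Lambda/\Lambda_k$. The set $\pi(A)+Y$ lies in $\pi(\Lambda(\kappa))$. By Lemma \ref{lem:cosets} it has $(D/D_k)^d\,\#Y\ge D^d/\kappa$ elements and cost at most $24\kappa'\cL^\ell D^{1+\eta}$.
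\end{proof}

\section{Proof of Theorem \ref{thm:main}}
Put $\mu=\mu(\Gamma)$ and let $f\ne0$. By \eqref{eq:degree} it suffices to show that $\deg_rf\ge tN^{\mu-\eps}$. As the degree is non-decreasing in $r$, we may assume $r\le p$ and $r\in p^\QQ$. Choose $\eta>0$ with $(d-1)(\ell+\mu)\eta<\eps$, let $\kappa$ be the constant of Proposition \ref{prop:induction}, and let $N\ge\kappa$.

Let $\Lambda$ be $\ZZ^\ell$ with $\kappa/N$ times the standard Euclidean norm, and let $\pi$ send the standard basis to $\gamma_1,\dots,\gamma_\ell$. Then $\pi(\Lambda(\kappa))\subset\Gamma_N$.

Let $\Delta\subsetneq\Lambda$ be primitive and let $U$ be the span of $\pi(\Delta)$. Since $\Lambda/\Delta$ surjects onto $\Gamma/\Gamma\cap U$, its rank is at least $\mu\cdot(d-d(\Delta))$. For the standard norm $\Delta$ has covolume at least $1$, and therefore
\[
\covol(\Lambda/\Delta)\le(\kappa/N)^{\rk(\Lambda/\Delta)}\le(\kappa/N)^{\mu\cdot(d-d(\Delta))}.
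\]
So $(\Lambda,\pi)$ is $D$-dense for $D=(N/\kappa)^\mu$.

Linearly independent elements of $\Gamma_N$ can be completed to a basis of $K^d$ by some of the $\gamma_i$. As these lie in $\cO_K^d$, the resulting determinant is bounded by the norm of the original wedge product. Since $\Gamma$ is Diophantine, $(\Lambda,\pi)$ is thus $(\kappa,N^\eta)$-separated for large $N$.

Proposition \ref{prop:induction} now gives a set $S\subset\Gamma_N$ with $\#S\gg N^{\mu d}$ and cost at most $\kappa N^{\mu+(\ell+\mu)\eta}$. By Proposition \ref{prop:zeros},
\[
\deg_rf\gg t\,N^{\mu-(d-1)(\ell+\mu)\eta},
\]
with an implied constant independent of $f$, $t$ and $N$. For large $N$ this gives $\deg_rf\ge tN^{\mu-\eps}$. \qed

\begin{thebibliography}{BCCT}

\bibitem[BCCT]{BCCT} J.~Bennett, A.~Carbery, M.~Christ and T.~Tao, \emph{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.

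\bibitem[BN]{BN} G.~Binyamini and D.~Novikov, \emph{The Pila--Wilkie theorem for subanalytic families: a complex analytic approach}, Compos. Math. \textbf{153} (2017), 2171--2194.

\bibitem[BL]{BL} E.~Bombieri and S.~Lang, \emph{Analytic subgroups of group varieties}, Invent. Math. \textbf{11} (1970), 1--14.

\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Springer, 1984.

\bibitem[Ca]{Cassels} J.~W.~S.~Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem[Fa]{Fargues} L.~Fargues, \emph{Th\'eorie de la r\'eduction pour les groupes $p$-divisibles}, arXiv:1901.08270.

\bibitem[FF]{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).

\bibitem[FN]{FN} S.~Fischler and M.~Nakamaye, \emph{Connecting interpolation and multiplicity estimates in commutative algebraic groups}, arXiv:1209.2354.

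\bibitem[GHH]{GHH} A.~Graham, P.~van Hoften and S.~Howe, \emph{$p$-adic Fourier theory in families}, arXiv:2507.05374.

\bibitem[KS]{KS} G.~Kings and J.~Sprang, \emph{$p$-adic $L$-functions for Hecke characters of totally imaginary fields}, preprint, 2026.

\bibitem[Ma]{Masser} D.~W.~Masser, \emph{On polynomials and exponential polynomials in several complex variables}, Invent. Math. \textbf{63} (1981), 81--95.

\bibitem[Rob]{Robba} P.~Robba, \emph{Lemmes de Schwarz et lemmes d'approximations $p$-adiques en plusieurs variables}, Invent. Math. \textbf{48} (1978), 245--277.

\bibitem[Roy]{Roy} D.~Roy, \emph{Interpolation sur des perturbations d'ensembles produits}, Bull. Soc. Math. France \textbf{130} (2002), 387--408.

\bibitem[ST]{ST} P.~Schneider and J.~Teitelbaum, \emph{$p$-adic Fourier theory}, Doc. Math. \textbf{6} (2001), 447--481.

\bibitem[SW]{SW} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. \textbf{1} (2013), 145--237.

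\bibitem[Se]{Serre} J.-P.~Serre, \emph{D\'ependance d'exponentielles $p$-adiques}, S\'eminaire Delange--Pisot--Poitou \textbf{7} (1965--1966), no.~2, expos\'e 15.

\bibitem[Wa1]{Wald} M.~Waldschmidt, \emph{Nombres transcendants et groupes alg\'ebriques}, with appendices by D.~Bertrand and J.-P.~Serre, Ast\'erisque \textbf{69--70} (1979).

\bibitem[Wa2]{Wald81} M.~Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. \textbf{63} (1981), 97--127.

\end{thebibliography}
\end{document}
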